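# Primitive coherent configurations of small motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\gamma>0$ such that a primitive coherent configuration on $n$ points, of any rank, either has motion at least $\gamma n$ or is a Cameron sandwich. This is Babai's motion conjecture, with the exceptions enlarged as Eberhard's examples require.

From a single automorphism of small support we construct a Euclidean embedding whose local inner products are almost integers. The averaging argument of Beke, Goh, Hatami, Jaffe and Naylor then splits its edge vectors into almost integral unit vectors, and these give the coordinates of a product of Johnson graphs.

## 1. Introduction

The minimal degree of a permutation group is the least number of points moved by a non-identity element. Its study goes back to Jordan and Bochert. Using the classification of finite simple groups, Liebeck and Saxl [LS] proved the following theorem: *a primitive group of degree $n$ and minimal degree less than $n/3$ lies between $A_m^d$ and $S_m\wr S_d$, acting on $d$-tuples of $k$-subsets of an $m$-set.*

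Babai proposed that such statements depend only on the regularity of the orbits on pairs, and not on the presence of a large group. We prove that this is so for the minimal degree, up to the value of the constant. We first recall the definitions.

A (homogeneous) *coherent configuration* on a finite set $X$ is a colouring $c$ of $X\times X$ with three properties. The diagonal is one colour class. The colour $i=c(x,y)$ determines $i^*=c(y,x)$. The number of $z$ with $c(x,z)=i$ and $c(z,y)=j$ depends only on $i$, $j$ and $c(x,y)$. The *rank* is the number of colours, and the configuration is *primitive* if each off-diagonal colour forms a connected digraph. Its *motion* is the minimal degree of its group of colour-preserving permutations, taken to be $|X|$ if that group is trivial.

Following Eberhard [E], we call the configuration a *Cameron sandwich* if $X$ can be identified with $\binom{[m]}k^d$ so that $c(x,y)$ is determined by the sequence $(|x_i\cap y_i|)_{i\le d}$ and determines the multiset of its entries.

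**Theorem 1.1.** *There is an absolute constant $\gamma>0$ such that every primitive coherent configuration on $n$ points either has motion at least $\gamma n$ or is a Cameron sandwich.*

The exceptions are needed, since a transposition of $[m]$ in one coordinate moves at most $2kn/m$ points of a sandwich. By a theorem of Wielandt (see [PS]), it follows that outside these exceptions every alternating section of the automorphism group has degree $O(\log n)$.

**The conjecture and previous progress.** Babai conjectured Theorem 1.1 with the orbital configurations of the groups above as the only exceptions; see [K2] for the statement and [B3] for the surrounding programme. Eberhard [E] refuted that form by constructing primitive sandwiches that do not come from groups, and proposed sandwiches as the right exceptional class.

Babai [B1] proved that the motion is $\Omega(\sqrt n)$ in rank at least three. Sun and Wilmes [SW] classified the primitive configurations with more than $\exp(\widetilde O(n^{1/3}))$ automorphisms. A linear bound on the motion was obtained by Babai [B2] in rank three and by Kivva [K2] in rank four. For distance-regular graphs, Kivva [K1] proved a linear bound with a constant depending on the diameter, and Pyber and Skresanov [PS] proved the bound $\Omega(n/\log^6n)$.

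**Connection to idempotent Schur multipliers.** Beke, Goh, Hatami, Jaffe and Naylor [BGHJN], building on Green and Sanders [GS], split a vector with almost integral inner products into two shorter such vectors by averaging over an almost constant family. We apply this to vectors of squared length $2$. The pieces are then unit vectors, so any two are almost equal, opposite or orthogonal. Because the argument does not depend on the dimension, it supplies coordinates in unbounded rank.

The use of roots to recognize graphs goes back to Cameron, Goethals, Seidel and Shult, and to Terwilliger and Neumaier; see [BCN, Chapters 3 and 4]. We also use Babai's observation [B1] that a fixed point of an automorphism $\sigma$ cannot distinguish $x$ from $\sigma x$.

**A note on notation.** We argue along a sequence of configurations and do not compute $\gamma$. Asymptotic notation refers to this sequence and is uniform over points, and exact assertions are made for all late enough terms. We write $a\approx b$ for $a=b+o(1)$.

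## 2. The key lemma

Let $\mathcal A$ be the space of real $X\times X$ matrices whose entries depend only on the colour. It is closed under products, transposes and entrywise functions, and it contains the spectral projections of its symmetric members. In particular, every sum $\sum_z\Phi(c(x,z),c(y,z))$ depends only on $c(x,y)$.

For the rest of the paper, fix a sequence of primitive configurations with non-identity automorphisms $\sigma$, whose supports $S$ have density $\epsilon=o(1)$. Passing to a power, we assume that $\sigma$ has prime order. It suffices to show that these configurations are eventually Cameron sandwiches.

Take disjoint $m$-sets $\Omega_1,\dots,\Omega_d$, called *blocks*. Let $P(m,k,d)$ be the graph whose vertices are the sets with $k$ elements in each block, two being adjacent if they differ by exchanging one element.

**Lemma 2.1** (Key lemma)**.** *There are a symmetric colour, with graph $\Gamma$, and positive integers $m,k,d$ with $k=o(m)$, such that*

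i) *every ball of radius $5$ in $\Gamma$ is isomorphic, centre to centre, to such a ball in $P=P(m,k,d)$; and*

ii) *at most $(1+o(1))m|S|$ edges of $\Gamma$ leave $S$.*

Section 3 deduces the theorem from this lemma. Section 4 proves the lemma by averaging, using an embedding that is constructed in Section 5.

## 3. Proof of the main theorem

We first identify the graph.

**Lemma 3.1.** *The graph $\Gamma$ is isomorphic to $P$. For $F\in\mathcal A$ and $x\in X$, the sum $\sum_{w\ni t}F(x,w)$ is the same for all $t\in\Omega_i\setminus x$.*

*Proof.* A neighbourhood in $P$ consists of $d$ disjoint $k\times(m-k)$ grids, and all its automorphisms extend to $P$. A vertex at distance $j\ge2$ from $v$ is determined by its neighbours at distance $j-1$. So a centred isomorphism between unit balls of $P$ and $\Gamma$ extends uniquely to each radius up to $5$.

We can therefore transport such isomorphisms along walks in $P$, and the transport around a triangle or square is trivial. Maurer [M] proved that in the basis graph of a matroid, such as $P$, every closed walk can be contracted through triangles and squares. We obtain a covering map $\pi:P\to\Gamma$.

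The nonzero Laplacian eigenvalues of $P$ are $m$, with eigenfunctions of the form $w\mapsto\sum_{a\in w}\phi(a)$, and values at least $2m-2$. By Lemma 2.1(ii), $m$ is an eigenvalue for $\Gamma$. Let $E\in\mathcal A$ be its spectral projection.

For $F\in\mathcal A$, the function $w\mapsto(FE)(\pi v,\pi w)$ has the above form and is constant on the neighbours of $v$. It therefore equals $\alpha+\beta|v\setminus w|$, with $\alpha,\beta$ independent of $v$. For $F=I$ we have $\beta\ne0$, so $\pi$ is injective. For general $F$, it follows that $FE$ is a multiple of $E$. Apply this to the function $1[t\in w]-1[t'\in w]$ and evaluate at $x$. ∎

For $F\in\mathcal A$ and $t\in\Omega_i\setminus x$, define the *influence*
$$J_t(x)=\sum_{w\ni t}\ \sum_{t'\in\Omega_i\setminus(x\cup w)}\bigl(F(x,w)-F(x,w-t+t')\bigr)^2,$$
and let $J^i(x)=\sum_{t\in\Omega_i\setminus x}J_t(x)$. The next proof is an instance of the Wigner–Eckart theorem.

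**Lemma 3.2.** *We have $J_t(x)\le2J^i(x)/m$.*

*Proof.* Put $f=F(x,\cdot)$ and $N=m-k$. Then $J_t(x)=\langle f,\Lambda_tf\rangle$, where $\Lambda_t=\sum_{t'\in\Omega_i\setminus x}(1-(t\,t'))$. Let $C$ be the sum of $1-\tau$ over all transpositions $\tau$ preserving $x$ and the blocks. Applied row by row, $C$ maps $\mathcal A$ to itself, since it uses exactly the neighbours $w'$ of $w$ with $|w'\cap x|=|w\cap x|$. It also commutes with $\Lambda_t$. So we may assume that $F$ is an eigenvector of $C$.

Decompose $f=\sum f_{j,D}$ according to $j=|w\cap\Omega_i\setminus x|$ and the representation $(N-D,D)$ of $\mathrm{Sym}(\Omega_i\setminus x)$, where $D\le j\le k$. On this representation the eigenvalues $\ell$ of $\Lambda_t$ lie in $\{D,N-D+1\}$, by the Jucys–Murphy formula [OV]. Split each $f_{j,D}$ by $\ell$.

The resulting pieces are distinguished by $j$, by the part of $C$ not acting on $\Omega_i\setminus x$, and by $C-\Lambda_t$. All three commute with multiplication by $1[t\in w]$, so the pieces remain orthogonal on $\{w:t\in w\}$.

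Let $a_0$ and $a_1$ be the squared norms of one piece on $\{t\notin w\}$ and $\{t\in w\}$. Its eigenvalue equation gives $(j-\ell)a_0=(N-j-\ell)a_1$, so $a_1/(a_0+a_1)=(j-\ell)/(N-2\ell)$. Interpolating between the two values of $\ell$, we get
$$\sum_{w\ni t}f(w)^2=\sum_{j,D}\Bigl(\alpha_{j,D}\|f_{j,D}\|^2+\frac{N-2j}{(N-2D)(N-2D+2)}\langle f_{j,D},\Lambda_tf_{j,D}\rangle\Bigr),$$
with $\alpha_{j,D}$ independent of $t$. The left side is independent of $t$, by Lemma 3.1 applied to the entrywise square of $F$. The fractions are all $(1+o(1))/m$ and $\Lambda_t\succeq0$. Hence the $J_t(x)$ agree up to a factor $1+o(1)$. ∎

**Lemma 3.3.** *If $xy$ is an edge and $|x\cap w|=|y\cap w|$, then $c(x,w)=c(y,w)$.*

*Proof.* For $F\in\mathcal A$, let $\Delta(F)$ be the sum of $(F(x,w)-F(y,w))^2$ over all such $w$. It is the same for all edges. We show that $\Delta=\Delta(F)$ vanishes, and we may assume $\Delta\ge\Delta(F^T)$.

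The automorphism $\sigma$ of $P$ is induced by a permutation of $\bigcup\Omega_i$. Let $M$ be its support. By Lemma 2.1(ii), some fixed vertex has $o(m)$ neighbours in $S$. This vertex must avoid $M$, and so $k|M|=o(m)$.

We claim that for every element $a$ and every block $i$,
$$\mathbf E_{x\ni a}J^i(x)=O(km\Delta).\tag{3.1}$$
There are $n'=nk/m$ vertices containing $a$. The terms of $\sum_{x\ni a}J^i(x)$ correspond to $x$ and edges $ww'$ in block $i$. Those with $a\in w$ contribute at most $n'km\Delta$.

For each other term, there are at least $m/2$ vertices $y=x-a+b$ with $b\notin w\cup w'$. Write $F(x,w)-F(x,w')$ as a sum of three differences through $F(y,w)$ and $F(y,w')$, and average over $b$. The two outer differences contribute $O(n'km\Delta)$. Each $y$ arises at most $k$ times, so the middle difference contributes $O(k/m)\cdot nkm\Delta$. This proves (3.1).

Take $a\in M$ and $b=\sigma a$. Almost all $x\ni a$ satisfy $x\cap M=\{a\}$, and then $y=\sigma x=x-a+b$. By (3.1) and Lemma 3.2, we can choose such an $x$ with
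$$\sum_{t\in M\setminus x}J_t(x)+\sum_{t\in M\setminus y}J_t(y)\le o(m)\Delta.$$
Let $D(w)=F(x,w)-F(y,(a\,b)w)$, so that $\Delta\le\|D\|^2$. Since $\sigma$ preserves $F$, we have $D(w)=0$ unless $w$ contains some $t\in M\setminus x$. Comparing $D(w)$ with the values $D(w-t+t')$ for $t'\notin x\cup w$ gives
$$(m-2k)\|D\|^2\le o(m)\Delta+2k|M|\,\|D\|^2.$$
Thus $\Delta\le o(1)\Delta$, uniformly in $F$. ∎

*Proof of Theorem 1.1.* By Lemma 3.3, $c(x,w)$ is unchanged when an element of $x\triangle w$ is exchanged for one outside $x\cup w$. As $m\ge6k$, it follows that $c(x,w)=\chi(x\cap w)$ for some function $\chi$.

Let $T+a$ and $T+b$ be possible intersections, with $a,b$ in one block. Choose a vertex $x\supseteq T+a$ avoiding $b$, and a vertex $w$ with $w\cap(x+b)=T$. The colour $\chi(T)$ determines the multiset of colours $c(x,w')$, taken over the neighbours $w'$ of $w$ closer to $x$. This multiset consists of the $\chi(T+t)$ for $t\in x\setminus T$, with positive multiplicities depending only on $T$ and the block of $t$. Replacing $x$ by $x-a+b$ gives $\chi(T+a)=\chi(T+b)$. So $c(x,w)$ is determined by the numbers $\delta_i=|\Omega_i\cap x\setminus w|$.

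Conversely, $c(x,w)$ determines $\sum\delta_i^2$, the number of neighbours of $w$ closer to $x$. It also determines the colours of those neighbours from $x$. By induction on distance, it therefore determines a multiset obtained from $(\delta_i)$ by lowering one entry by $1$. The change in the sum of squares identifies that entry. Hence the configuration is a Cameron sandwich. ∎

## 4. Proof of the key lemma

Given distinct vectors $(u_x)_{x\in X}$ and a nonnegative matrix $\mu$ with zero diagonal, write
$$r_{xy}=u_x-u_y,\qquad \Sigma_x=\sum_y\mu(x,y)\hat r_{xy}\hat r_{xy}^T,\qquad T(x,w)=\{y:c(y,w)=c(x,w)\}.$$
A hat denotes normalization to unit length, and matrices carry the Hilbert–Schmidt norm.

**Proposition 4.1.** *There are a symmetric colour with graph $\Gamma$, vectors $u_x$ with Gram matrix in $\mathcal A$, and a symmetric nonnegative $\mu\in\mathcal A$, taking a value $1/m$ on edges, with the following properties.*

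a) *We have $|r_{xy}|=\Omega(1)$ for $x\ne y$. Each edge has $|r_{xy}|^2\approx2$ and at least $(1-o(1))m$ common neighbours.*

b) *If $x$ and $w$ are at bounded distance in $\Gamma$, then $\mu(x,T(x,w))\approx|r_{xw}|^2/2$ and*
$$\sum_y\mu(x,y)\bigl(\sqrt2\,\langle\hat r_{xy},r_{xw}\rangle-1_{T(x,w)}(y)\bigr)^2=o(1).$$

c) *Each edge has $|\Sigma_x-\Sigma_y|=O(1)$.*

d) *Some triangle $xyz$ has $\langle r_{xy},\Sigma_zr_{xy}\rangle=o(1)$.*

e) *At most $(1+o(1))m|S|$ edges leave $S$.*

The term $y=w$ in (b) shows that $\mu(x,w)=o(1)$ at bounded distance. In particular $m\to\infty$.

The averaging step uses the following result, which refines work of Goh and Hatami.

**Proposition 4.2** ([BGHJN, Proposition 5.3])**.** *Let $V$ be a finite set of Euclidean vectors of length at most $\rho$, and let $0<\eta\le1$ and $\delta>0$. Some $V'\subseteq V$ with $|V'|\ge(\eta/2)^{\rho^2/\delta^2}|V|$ has this property: for each unit vector $e$, all but an $\eta$ proportion of the numbers $\langle e,v\rangle$, $v\in V'$, lie in one interval of length $2\delta$.*

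We work in a ball of large constant radius about an arbitrary base point. Only vertices and edges within a bounded distance of the base point will be used, so we may take the radius large enough that the boundary plays no role.

**Claim 4.3.** *The vertices of the ball can be labelled by distinct binary strings so that $|r_{xy}|^2\approx|x\triangle y|$, where $x\triangle y$ is the set of coordinates in which the labels differ.*

*Proof.* For an edge $xy$, apply Proposition 4.2 to the vectors $r_{xz}$, with $z$ a common neighbour. Take $\delta$ to be a small constant. Let $\eta\to0$ so slowly that the resulting set $Z$ is much larger than the exceptional sets of $o(m)$ neighbours in (b). Put
$$a=\mathbf E_{z\in Z}r_{xz},\qquad b=\mathbf E_{z\in Z}r_{yz},\qquad\text{so that}\qquad r_{xy}=a-b.$$

For each $w$ in the ball, almost all of the numbers $\langle r_{xz},r_{xw}\rangle$ are within $o(1)$ of the same element of $\{0,1\}$. Hence so is $\langle a,r_{xw}\rangle$. The same holds for $b$, with $y$ in place of $x$.

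For two such averages $a,a'$, the array $\langle r_{xz},r_{x'z'}\rangle$ is almost a constant integer along each row and each column. Therefore $\langle a,a'\rangle$ is within $o(1)$ of an integer. Now $|a|^2=\mathbf E_z\langle a,r_{xz}\rangle\le1+o(1)$, while $\langle a,r_{xy}\rangle\approx1$. Thus $|a|\approx1$, and likewise $|b|\approx1$.

Any two of the averages are consequently almost equal, opposite or orthogonal. Choose representatives $e_t$ of their classes up to sign. Up to $o(1)$, the function $w\mapsto\langle e_t,u_w\rangle$ takes two values differing by $1$, and this defines the bit $t$ of $w$. Summing edge vectors along a path gives the distance formula, and (a) shows that the labels are distinct. ∎

Each edge thus *flips* two coordinates. Write $x+\{a,b\}$ for the result of flipping $a$ and $b$. Let $\mu_x(t)$ be the $\mu(x,\cdot)$-mass of the vertices $x+\{t,t'\}$ in the ball. Let $E(x,t)$ be the set of $t'$ for which $x+\{t,t'\}$ is a neighbour of $x$. Its normalized size $n_x(t)=|E(x,t)|/m$ is at most $\mu_x(t)$.

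If $y\in T(x,w)$, then $\langle r_{xy},r_{xw}\rangle=|r_{xy}|^2/2$. So by (b), up to mass $o(1)$, the set $T(x,w)$ consists of the vertices $x+\{t,t'\}$ with $t\in x\triangle w$ and $t'\notin x\triangle w$. Using (b) again,
$$\sum_{t\in x\triangle w}\mu_x(t)\approx\tfrac12|x\triangle w|,\qquad 2\langle r_{ww'},\Sigma_xr_{ww'}\rangle\approx\sum_{t\in w\triangle w'}\mu_x(t).\tag{4.1}$$
Counting the neighbours of $x$ in $T(x,w)$ shows also that
$$\sum_{t\in x\triangle w}n_x(t)\text{ is determined by }c(x,w)\text{ up to }o(1).\tag{4.2}$$
If an edge $xy$ flips $\{a,b\}$, then (a) and (4.1) give
$$n_x(a)\approx\mu_x(a)\approx1-n_x(b)\approx n_y(b).\tag{4.3}$$
Call the edge *pure* if one of $n_x(a),n_x(b)$ is $o(1)$. A pure edge exists, by (d) and (4.1). We will show that all edges are pure.

**Claim 4.4.** *Let $xy$ be an edge flipping $\{a,b\}$, with $n_x(a)=\Omega(1)$. If $x\triangle w$ contains $a$ but not $b$, then $c(x,w)=c(y,w)$. In particular, any two neighbours of $x$ that flip $a$ are adjacent.*

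*Proof.* By (b), all but $o(m)$ of the neighbours $z$ of $x$ that flip $a$ are adjacent to $y$ and lie in both $T(x,w)$ and $T(y,w)$. One such $z$ suffices. ∎

**Claim 4.5.** *If an edge $xy$ does not flip $a$, then $\mu_y(a)\approx\mu_x(a)$. If also $n_x(a)=\Omega(1)$, then $n_y(a)\approx n_x(a)$.*

*Proof.* Suppose $\mu_x(a)-\mu_y(a)\ge\delta$ for a fixed $\delta>0$. There are unboundedly many vertices $w=x+\{a,s\}$ at bounded distance, and (4.1) gives $\mu_y(s)-\mu_x(s)\ge\delta-o(1)$ for them. Pairing them gives unboundedly many almost orthogonal vectors $r_{ww'}$ with $\langle r_{ww'},(\Sigma_y-\Sigma_x)r_{ww'}\rangle\ge\delta-o(1)$. This contradicts (c).

For the second assertion, take a neighbour $z=x+\{a,b\}$ of $x$ with $|y\triangle z|=4$. Since $n_y\le\mu_y$, it suffices to show that $\sum_{t\in y\triangle z}n_y(t)\approx2$. By (4.2), we may check this on any triple with the same colours. We may therefore assume that $xz$ is pure, with $n_x(a)\approx1$.

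Write $y=x+\{p,q\}$ with $n_x(p)\ge1/3$, and take another neighbour $y'=x+\{p,q'\}$ with $q'\notin\{a,b\}$. As $\mu_{y'}(a)\approx1$, there is a vertex $w=y'+\{a,s\}$ in $T(y',z)$ with $s$ a new coordinate. By (4.1) and the first assertion, $\mu_x(s)\approx\mu_y(s)\approx0$.

Claim 4.4 gives $c(x,w)=c(y,w)$ and $c(x,y')=c(y,y')$. Subtracting the two instances of (4.2) yields $n_y(a)\approx n_x(a)\approx1$, as required. ∎

**Claim 4.6.** *Suppose $a\ne b$ and $n_x(a)+n_x(b)\ge5/4$. If $p\in E(x,a)$ and $b'\in E(x,b)$ are distinct, then $x+\{a,p,b,b'\}$ is a common neighbour of $x+\{a,p\}$ and $x+\{b,b'\}$.*

*Proof.* Write $[st]=x+(\{a,b\}\triangle\{s,t\})$. By (4.3) and Claim 4.5, each vertex $v=[st]$ used below has $n_v(s)+n_v(t)\ge5/4-o(1)$.

Let $v=[st]$ and $v'=[st']$ be adjacent, and let $w=[ef]$ be a vertex with $e,f\notin\{s,t,t'\}$. Then $c(v,w)=c(v',w)$, so $v$ and $v'$ have equally many neighbours differing from $w$ in two coordinates. No neighbour of $v$ flips $\{s,t\}$ or $\{e,f\}$, by (4.1) and (4.3), and similarly for $v'$. Each of $[se],[sf]$ is adjacent to both $v,v'$ or to neither. Hence
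$$|\{e,f\}\cap E(v,s)|=|\{e,f\}\cap E(v',s)|.\tag{4.4}$$

Put $x'=[ab']$ and $y=[bp]$. By symmetry, it suffices to prove that $p\in E(x',a)$. Suppose not, and choose $q\in E(y,b)\setminus\{a,b'\}$. Then (4.4), for $xx'$ and $[pq]$, gives $q\in E(x',a)\setminus E(x,a)$.

We show that $q\notin E(x,b)$. Otherwise (4.4), for $xy$ and $[b'q]$, shows that $y'=[pb']$ is adjacent to $y$. Then (4.4), for $yy'$ and $[aq]$, shows that $y'$ is adjacent to $x'$ or to $[b'q]$. By Claim 4.4, it is adjacent to $x'$ in either case, contrary to our supposition.

Exchanging the roles of $x$ and $x'$, the same argument shows that any $p'\in E([b'q],b')\setminus\{a,b,p\}$ lies outside $E(x',b')$, and hence outside $E(x,b)$. Now (4.4) fails for $xy$ and $[qp']$, because $q\in E(y,b)$. ∎

**Claim 4.7.** *Every edge is pure.*

*Proof.* Consider paths $z,x,y$ with $|y\triangle z|=4$. We first establish two facts. The ends of every such path have at least two common neighbours. Also, for a given edge $zx$, they have more than two for only $o(m^2)$ choices of $y$.

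By coherence, we may check both facts when $z=x+\{a,b\}$ with $n_x(a)\approx1$. The first follows from Claim 4.6. For the second, a third common neighbour has the form $z+\{b,t\}$ or $z+\{a,t\}$ with $t\in x\triangle y$. The former allows $O(m)$ choices of $t$ and then $o(m)$ choices of $y$. The latter allows $o(m)$ choices of $t$ and then $O(m)$ choices of $y$.

Suppose now that an edge $xy$ flips $\{p,q\}$ with $n_x(p),n_x(q)=\Omega(1)$. Choose at random $a\in E(x,p)$, $b\in E(x,a)$ and $s\in E(y,a)$. By (4.3) and Claim 4.5, the masses of these five coordinates stay bounded away from $0$ and $1$ at all vertices considered. So two neighbours of a vertex that flip the same one of them are adjacent.

Name vertices by their difference from $x$, and put $y=pq$, $z=ab$, $x_1=ap$ and $w=apqs$. By the second fact, with probability $1-o(1)$ the only common neighbours of $y,z$ are $x,x_1$, and the only common neighbours of $x,w$ are $y,x_1$.

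In that event, consider a common neighbour $v\ne x_1$ of $w$ and $z$. It cannot be $aq$, $as$ or $abpq$, since each would be a third common neighbour of one of those pairs. If $v=abps$, then $x_1v$ is an edge flipping $\{b,s\}$. Otherwise $v=abqs$, and $x,v$ have a common neighbour other than $z$. The candidates $aq$, $as$, $bq$ and $qs$ are excluded in the same way, so it is $bs$.

Fix a typical $a$. At one of $x,x_1$, the pairs $\{b,s\}$ flipped by edges form a graph with $O(m)$ vertices and $\Omega(m^2)$ edges. Some edge of this graph lies in $\Omega(m^2)$ four-cycles. Opposite edges of a four-cycle give two vertices with at least three common neighbours, contradicting the second fact. ∎

*Proof of Lemma 2.1.* Identify each vertex $x$ with the set of coordinates $t$ for which $\mu_x(t)\approx1$. By (4.3) and Claims 4.5 and 4.7, every edge is an exchange, and $|E(x,a)|=(1+o(1))m$ for each $a\in x$.

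The sets $E(x,a)$ are pairwise equal or disjoint. Indeed, suppose $b',b''\in E(x,b)$ and $b'\in E(x,a)$. Take $w=x-a+q$ with $q\in E(x,a)\setminus\{b',b''\}$. By Claim 4.4, $w$ has the same colour to $x-b+b'$ and $x-b+b''$. Count the neighbours of $w$ that differ from each of these by one exchange. Since $b',b''\in E(w,b)$ by Claim 4.6, and $b'\in E(w,q)$, we get $b''\in E(w,q)$. Hence $b''\in E(x,a)$.

Define the blocks at $x$ to be the sets $E(x,a)\cup\{a'\in x:E(x,a')=E(x,a)\}$. By Claims 4.4 and 4.6, they do not change along an edge. The edges are exactly the exchanges within blocks. Thus the ball of radius $5$ is a ball in a product of Johnson graphs $J(m_i,k_i)$, where $m_i=(1+o(1))m$ and $k_i=o(m)$.

An edge in block $i$ has $m_i-2$ common neighbours. It extends to $(k_i-1)(m_i-k_i-1)$ induced paths of length two whose ends have four common neighbours. Coherence therefore makes $m_i$ and $k_i$ independent of $i$ and of the base point. This proves (i), and (ii) is Proposition 4.1(e). ∎

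## 5. Construction of the embedding

It remains to prove Proposition 4.1. The main task is to show that $1_S$ is almost a first eigenfunction of a random walk defined by $\sigma$.

Functions on $X$ may take vector or matrix values. We write $(f,f')=\mathbf E_x\langle f(x),f'(x)\rangle$, with norm $\|f\|$. The average over pairs $(x,y)$ of colour $i$ is $\mathbf E_i$, and $\nabla f=f(x)-f(y)$. Let $P_i$ be the stochastic adjacency matrix of colour $i$, and let $L_i=I-(P_i+P_i^T)/2$. If $\lambda_0$ is the least nonzero eigenvalue of any $L_i$, then primitivity gives, for each off-diagonal colour,
$$\mathbf E_i|\nabla f|^2=2(f,L_if)\ge2\lambda_0\bigl(\|f\|^2-|\mathbf Ef|^2\bigr).\tag{5.1}$$

Let $\mathbf E_S$ denote the average over $x\in S$ and $\tau\in\langle\sigma\rangle\setminus\{1\}$. Let $\nu$ be the law of $c(x,\tau x)$, and set $R=\sum\nu_iP_i$ and $L=I-R$. These matrices are symmetric. A function of the colour has the same mean on the pairs $(x,\tau x)$ as on the steps of $R$.

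Let $p$ be the order of $\sigma$, let $\Pi=I-p^{-1}\sum_j\sigma^j$ on $\mathbf R^X$, and put $\epsilon'=(1-1/p)\epsilon$. Then
$$\operatorname{tr}(\Pi O)=\epsilon'\operatorname{tr}(LO)\qquad(O\in\mathcal A).\tag{5.2}$$
Since $\Pi$ commutes with $\mathcal A$, we get $\operatorname{tr}([L,A]B)=0$ for all $A,B\in\mathcal A$. So $L$ is central in $\mathcal A$.

An *embedding of level $\ell>0$* is the family of columns $u_x$ of a positive semidefinite $U\in\mathcal A$ such that $|u_x|^2=1/\ell$ and $L$ has spectrum in $[\ell,2\ell]$ on the range of $U$. Given one, put
$$g(x)=\Pi u_x,\qquad h=|g|,\qquad h_\theta=(h-\theta)_+,\qquad\kappa=\lambda_0/\ell.$$
Then $g$ vanishes off $S$, and $r_{x,\tau x}=(1-\tau)g(x)$. By (5.1), $|r_{xy}|^2\ge2\kappa$ for $x\ne y$, so $h^2\ge\kappa/2$ on $S$. By (5.2), $\epsilon/2\le\|h\|^2\le2\epsilon$. Writing $|r_i|$ for the length of colour $i$, we also have
$$\epsilon'\ell|r_i|^2\le\mathbf E_i|\nabla g|^2\le2\epsilon'\ell|r_i|^2.\tag{5.3}$$

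**Lemma 5.1.** *For $\theta>0$, let*
$$\Sigma^\theta_x=\frac1\ell\sum_yR(x,y)\frac{r_{xy}r_{xy}^T}{\max(|r_{xy}|,\theta)^2},\qquad F_\theta(x)=|\Pi\Sigma_x^\theta|.$$
*If $M$ is the identity or a nonnegative combination of the $L_i$, then*
$$(F_\theta,MF_\theta)+\epsilon\ell(\Sigma^\theta,M\Sigma^\theta)=O(\theta^{-2})(g,Mg).$$
*Moreover $h(x)^2F_\theta(x)=\Omega(\kappa\|h_\theta\|^2/\epsilon)$ for every $x\in S$.*

*Proof.* Call a linear combination of functions $z\mapsto\sum_xA(z,x)(Bu)_x(B'u)_x^T$, with $A,B,B'\in\mathcal A$, a *field*. Both $\Sigma=\Sigma^\theta$ and $M\Sigma$ are fields. For fields $Y,Y'$, expanding the sums shows that $\langle r_{zw},Y_zr_{zw}\rangle$ and $\operatorname{tr}(Y_zY'_w)$ depend only on $c(z,w)$, and that $\mathbf E_zY_zY'_z\in\mathcal A$.

Let $G_x=\mathbf E_\tau\, r_{x,\tau x}r_{x,\tau x}^T/\max(|r_{x,\tau x}|,\theta)^2$. Then $\epsilon\ell(\Sigma,Y)=(G,Y)$ for every field $Y$. Since $G=\Pi G$, (5.2) gives
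$$(\Pi\Sigma,M\Pi\Sigma)\le2\epsilon\ell(\Sigma,M\Sigma)=2(G,M\Pi\Sigma).$$
By Cauchy–Schwarz, each term is at most $4(G,MG)$. The matrix $G_x$ is an $O(1/\theta)$-Lipschitz function of $g(x)$ vanishing at $0$, so the first assertion follows.

For the second, let $i=c(x,\sigma^{\pm1}x)$ and $Y_z=\sum_yP_i(z,y)r_{zy}r_{zy}^T$. Where $h\ge\theta$, we have $G\succeq\hat g\hat g^T/4$. Also $\langle\hat g(z),r_{zy}\rangle\ge h(z)-h(y)$. Hence
$$4h(x)^2F_\theta(x)\ge(\Sigma,Y)=\frac{(G,Y)}{\epsilon\ell}\ge\frac{\mathbf E_i(\nabla h_\theta)_+^2}{4\epsilon\ell}.$$
The two choices of $i$ are transposes of each other. Add the two inequalities and apply (5.1). ∎

We will use one more observation. Let $M$ be a nonnegative combination of the $L_i$ with least nonzero eigenvalue $1$. The form $B(f)=(f,Mf)-\|f\|^2+|\mathbf Ef|^2$ is positive semidefinite. If $Mg=g$, the triangle inequality gives $(1-M)h\ge0$, and so $B(h)\le(\mathbf Eh)^2$. By Cauchy–Schwarz,
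$$|((1-M)h,f)|\le\mathbf Eh\cdot\bigl(\|f\|+(f,Mf)^{1/2}\bigr).\tag{5.4}$$

**Claim 5.2.** *The least nonzero eigenvalue $\lambda$ of $L$ is $O(\lambda_0)$.*

*Proof.* Choose $i$ attaining $\lambda_0$, and put $M=L_i/\lambda_0$. Take the embedding given by a joint eigenspace on which $M=1$ and $L=\ell$. We show that $\kappa=\Omega(1)$.

Let $\bar h=\mathbf E_Sh\le\sqrt2$ and $\theta=1/(8\bar h)$. Then $\|h_\theta\|^2\ge\|h\|^2-2\theta\mathbf Eh\ge\epsilon/4$. If $x\in S$ is joined in colour $i$ or $i^*$ to a point outside $S$, then $h(x)\le|r_i|=\sqrt{2\kappa}$. By Lemma 5.1, $F_\theta(x)\ge1/C$ at all such points, for an absolute constant $C$.

Let $f=1$ on $S$ and $f=\min(CF_\theta,1)$ elsewhere. Then $\|f\|^2=O(\epsilon)$ and $(f,Mf)=O(\epsilon\bar h^2)$. Using $t\le(1+t^2)/2$, we obtain
$$(h,Mf)=\frac1n\sum_{x\in S,\,z\notin S}|M(x,z)|\,h(x)(1-f(z))\le\tfrac12\mathbf E[(1-M)h]+O(\sqrt\kappa\,\epsilon\bar h^2).$$
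Both $\mathbf E[(1-M)h]$ and $(h,f)$ equal $\epsilon\bar h$. Therefore $((1-M)h,f)\ge\epsilon\bar h(1/2-O(\sqrt\kappa))$. By (5.4), the left side is $o(\epsilon\bar h)$. ∎

From now on, all embeddings have level $\lambda$. Put $\mu=R/\lambda$, $\mathcal L=L/\lambda$ and $\mathcal E(f)=(f,\mathcal Lf)$. All distances, and all values of $h$ on $S$, are $\Omega(1)$. For a small constant $\theta$, the field $\Sigma^\theta$ is the $\Sigma$ of Section 4. So $F=|\Pi\Sigma|$ satisfies $\|F\|^2+\mathcal E(F)=O(\epsilon)$.

Comparing the two bounds of Lemma 5.1 on the half of $S$ where $h\le2$ gives
$$\mathbf E_Sh_\theta^2=O(1/\theta).\tag{5.5}$$
Thus $h^2$ is uniformly integrable on $S$, and so is $|r_i|^2$ under $\nu$.

**Claim 5.3.** *We have $\mathcal E(1_S)=(1+o(1))\epsilon$.*

*Proof.* The lower bound follows from the definition of $\lambda$. For the upper bound, use the embedding given by the $\lambda$-eigenspace of $L$, so that $\mathcal Lg=g$. Define a symmetric measure on $S\times S$ by
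$$\mathfrak e(x,y)=\frac{\mu(x,y)e(x,y)}{|S|},\qquad e(x,y)=\frac{(h(x)-h(y))^2}{h(x)h(y)}.$$
Its total mass is $O(1)$. Dividing $(1-\mathcal L)h\ge0$ by $h$ and averaging over $S$ gives $\mathcal E(1_S)/\epsilon\le1+\mathfrak e(S\times S)/2$. So it suffices to show that $\mathfrak e$ has mass $o(1)$.

Let $H_t=e^{-t\mathcal L}$, let $Z_t$ be the corresponding walk from $x$, and put $s_t=H_t1_S$. Times range over a fixed interval $[0,T]$. Since $(h,H_th)\le e^{-t}\|h\|^2+(\mathbf Eh)^2$ and $(g,H_tg)=e^{-t}\|h\|^2$,
$$\mathbf E_S\mathbf E\bigl[h(x)h(Z_t)|\hat g(x)-\hat g(Z_t)|^2\bigr]=O(\epsilon).\tag{5.6}$$
For $A\ge1$, we have $e^{-t}h\le H_th\le As_t+H_th_A$ and $\|H_th_A\|\le e^{-t}\|h_A\|+\mathbf Eh$. By (5.5), it follows that
$$s_t=\Omega(e^{-t}/A)\text{ on all but a proportion }O(1/A)+o(1)\text{ of }S.\tag{5.7}$$

Define a second measure by
$$\mathfrak n[\Phi]=\mathbf E_S\sum_y\mu(x,y)\langle\hat r_{x,\tau x},\hat r_{xy}\rangle^2\Phi(x,\tau,y).$$
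Its $(x,\tau)$-marginal has density at most $F(x)$, which is bounded in $L^2$. By coherence, the joint distribution of $c(x,\tau x)$ and $c(x,y)$ under $\mathfrak n$ is symmetric. So a property of almost all $(x,\tau)$ holds outside $\mathfrak n$-mass $o(1)$. If it depends only on $c(x,\tau x)$, it also holds for $c(x,y)$.

Sets of pairs with small $\mathfrak n$-mass have uniformly small $\mathfrak e$-mass, up to $o(1)$. Indeed, pairs where $h(x)$, $h(y)$ or $|r_{xy}|$ exceeds $A$ have $\mathfrak e$-mass $O(1/A)$, by $\mathcal E(h)=O(\epsilon)$, (5.3) and (5.5). On the remaining pairs, use
$$|\nabla h|\le|\langle\hat g(x),r_{xy}\rangle|+h(y)\bigl(1-\langle\hat g(x),\hat g(y)\rangle\bigr).$$
The square of the first term is at most $4A^2\mathbf E_\tau\langle\hat r_{x,\tau x},\hat r_{xy}\rangle^2$. The second term contributes $o(1)$, since $\mathcal E(g)-\mathcal E(h)\le(\mathbf Eh)^2$.

Write $f_{xy}(w)=\langle r_{xy},u_w\rangle$. We proceed in four steps.

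*Step 1: $f_{xy}$ rarely vanishes while the walk is in $S$.* We show that
$$\int_0^T\mathfrak n\bigl[\Pr(Z_t\in S,\ f_{xy}(Z_t)=0)\bigr]\,dt=o(1).\tag{5.8}$$
Choose $x\in X$ uniformly, then $y\sim R(x,\cdot)$, $z\sim H_t(x,\cdot)$ and $z'\sim R(z,\cdot)$. With $f=f_{xy}$ and $\operatorname{sgn}0=0$, put
$$\beta=|f(z')|-\operatorname{sgn}(f(z))f(z')\ge0.$$
The mean of $\beta/\lambda$ over $z'$ is $(1-\mathcal L)|f|(z)$. Hence
$$\lambda^{-1}\int_0^Te^t\,\mathbf E\beta\,dt=2e^T\,\mathbf E\,H_Tf_-(x),$$
where $f_-$ is the negative part. As $H_Tf_-(x)$ depends only on $c(x,y)$, we may compute its mean with $x\in S$ and $y=\tau x$. Then $f_-(w)\le2h(x)h(w)|\hat g(x)-\hat g(w)|$, so the mean is $o(1)$ by (5.6).

On the other hand, the conditional mean of $\beta$ given $(z,z')$ depends only on $c(z,z')$. For the terms $|f(z')|$ and $\operatorname{sgn}(f(z))\langle u_x,u_{z'}\rangle$, this is seen by summing first over $y$. For the remaining term, sum first over $x$. We may therefore take $z\in S$ and $z'=\tau z$. Restricting to $x\in S$ and $f(z)=0$, and using the symmetry of $H_t$, we get
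$$\int_0^T\mathbf E_S\sum_y\mu(x,y)\,\mathbf E\bigl[1_{Z_t\in S,\,f(Z_t)=0}\,\langle\hat r_{xy},\hat r_{Z_t,\tau Z_t}\rangle^2\bigr]dt=o(1).$$
By (5.6), the vector $v=\hat r_{Z_t,\tau Z_t}-\hat r_{x,\tau x}$ tends to zero in probability on the event $Z_t\in S$. Since $\langle v,\Sigma_xv\rangle\le|v|^2F(x)$, this proves (5.8).

*Step 2: $s_t$ takes almost equal values at the two ends.* The number $s_t^{xy}=\Pr(f_{xy}(Z_t)\ne0)$ depends only on $c(x,y)$. By (5.6), $s_t^{x,\tau x}\approx s_t(x)$ for almost all $(x,\tau)$. Comparing $\tau$ with $\tau^{-1}$ shows that $s_t^{xy}\approx s_t^{yx}$ for $\nu$-almost all colours.

By (5.8), $s_t^{x,\tau x}\le s_t^{xy}+o(1)$ outside $(\mathfrak n\times dt)$-mass $o(1)$. The symmetry of $\mathfrak n$ gives the reverse inequality. Thus $s_t(x)\approx s_t^{xy}\approx s_t^{yx}$ outside such a set. Since $\mathfrak e$ is symmetric,
$$\int_0^T\mathfrak e\bigl[|\nabla s_t|\bigr]dt=o(1).\tag{5.9}$$

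*Step 3: $\mathfrak n$ is carried by steps of bounded total rate.* Given $\delta>0$, we find a set $\mathcal Y$ of pairs whose complement has $\mathfrak n$-mass at most $\delta+o(1)$, such that $\sum_{y:(x,y)\in\mathcal Y}\mu(x,y)=O_\delta(1)$ for every $x$.

Put $f=f_{xy}(Z_t)$ and $\phi=\langle\hat g(x),u_{Z_t}\rangle$. First take $y=\tau x$. By (5.5) and (5.6), for almost all $(x,\tau)$ both variables have negative parts of $L^2$ norm $o(1)$. With probability $1-o(1)$, both are $\Omega(1/h(x))$ if $Z_t\in S$, and they are zero otherwise. Their second moments are bounded in probability. The law of $f$ depends only on $c(x,y)$, so these facts about that law carry over to $\mathfrak n$.

After discarding $\mathfrak n$-mass $\delta/2$, we may therefore assume that $h(x)$, $|r_{xy}|$ and both second moments are at most $A$, and that $s_t(x)\ge e^{-t}/A$. By Step 1, we may also assume that $f,\phi\ge1/A$ whenever $Z_t\in S$, except with probability $o(1)$. Here $A$ depends only on $\delta$, and $t$ can be chosen in any fixed unit interval. For $t$ large enough,
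$$\operatorname{Cov}(f,\phi)\ge e^{-t}A^{-3}-e^{-2t}A^3-o(1)=\Omega_\delta(1).$$
The covariance also equals
$$\int_0^te^{-2(t-s)}\,\mathbf E\sum_z\mu(Z_s,z)\langle r_{xy},r_{Z_sz}\rangle\langle\hat g(x),r_{Z_sz}\rangle\,ds.$$
Insert the weight $\min(1,\theta^2/|r_{Z_sz}|^2)$ for a large constant $\theta$. By Cauchy–Schwarz, (5.3) and (5.5), this loses at most half of the lower bound, outside a further small set. What remains is $\langle r_{xy},v_x\rangle$, where $|v_x|\le\theta^2\int_0^tH_sF_\theta(x)\,ds$ is bounded in $L^2(S)$.

Discard one more small set, so that $|v_x|$ and $\langle\hat r_{xy},\Sigma_x\hat r_{xy}\rangle$ are $O_\delta(1)$. This is possible because the latter depends only on $c(x,y)$ and is at most $F(x)$ when $y=\tau x$. Let $\mathcal Y$ be the remaining pairs. If those at $x$ have $\mu$-mass $N$, then summing over them and using Cauchy–Schwarz gives
$$\Omega_\delta(N^2)\le\Bigl|\sum_y\mu(x,y)\hat r_{xy}\Bigr|^2\le O_\delta(N^{3/2}).$$
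Hence $N=O_\delta(1)$.

*Step 4: conclusion.* Apply (5.4) to $s_t1_S/h$ and to $s_t1_{X\setminus S}$. Both have squared norm and energy $O(\epsilon)$. With $a_t=\mathbf E_Ss_t$, expanding the two resulting identities gives
$$-a_t'-a_t=\tfrac12\mathfrak e[s_t(x)]+O\Bigl(\frac1{|S|}\sum_{x,y\in S}\mu(x,y)|\nabla s_t|(\sqrt e+e)\Bigr)+o(1).$$
The error integrates to $o(1)$. For the term with $e$, this is (5.9). For the term with $\sqrt e$, use Cauchy–Schwarz: on $\mathcal Y$ with Step 3 and (5.9), and off $\mathcal Y$ with $\mathcal E(s_t)=O(\epsilon)$. Then let $\delta\to0$.

Multiplying by $e^t$ and integrating yields $\int_0^Te^t\,\mathfrak e[s_t(x)]\,dt\le2+o(1)$. By (5.7),
$$\mathfrak e(S\times S)\le O(A/T)+\eta(A)+o(1),$$
where $\eta(A)\to0$ as $A\to\infty$. Let $T\to\infty$ and then $A\to\infty$. ∎

*Proof of Proposition 4.1.* By Claim 5.3, the projection $f_0$ of $1_S$ to a suitable spectral interval $[1,1+o(1)]$ of $\mathcal L$ satisfies $\|1_S-f_0\|^2+\mathcal E(1_S-f_0)=o(\epsilon)$. Define $K\in\mathcal A$ to have the value $\mathbf E_if_0(x)f_0(y)/(\lambda\|f_0\|^2)$ on colour $i$.

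For $O\in\mathcal A$, the trace of $KO$ is a fixed positive multiple of $(f_0,Of_0)$. Taking $O$ to be spectral projections shows that $K\succeq0$ and that its range lies in the chosen spectral interval. Use the embedding $U=K^{1/2}$. The factor $2$ in (5.3) is now $1+o(1)$.

Put $\psi_i=\mathbf E_i|\nabla1_S|^2/(2\epsilon\lambda)$. Then $\psi_i-|r_i|^2/2\to0$ in $L^1(\nu)$. Since $B(1_S)=o(\epsilon)$ for $M=\mathcal L$, Cauchy–Schwarz gives
$$(\mathcal L1_S,f)=(1_S,f)+o(\epsilon)\quad\text{whenever }\|f\|^2+\mathcal E(f)=O(\epsilon).\tag{5.10}$$
Apply this to $\min(h,A)^2$ and use (5.5). It shows that pairs with exactly one end in $S$ contribute at least $\|h\|^2-o(\epsilon)$ to $\mathcal E(g)=(1+o(1))\|h\|^2$. Thus pairs inside $S$ contribute $o(\epsilon)$.

We next compare colours. Give the triples $(x,y,z)$ with $y=\tau x$ the measure $\mathbf E_S\sum_z\mu(x,z)$. The distribution of their colours is symmetric in $y$ and $z$. Call a triple an *exit* if $z\notin S$. Exits have total mass $1+o(1)$, and they satisfy
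$$c(y,z)=c(x,z),\qquad\langle r_{xy},r_{xz}\rangle=|r_{xy}|^2/2=\Omega(1).$$

The integral of $\langle\hat r_{xy},r_{xz}\rangle^2$ over non-exits is $o(1)$, and hence so is its integral over $\{c(y,z)\ne c(x,z)\}$. Exchange $y$ and $z$, and discard long $r_{xz}$ using (5.5). We find that almost all exits also satisfy $c(z,y)=c(x,y)$, and so $c(x,z)=c(x,\tau x)^*$. Replacing $\tau$ by $\tau^{-1}$ shows that *almost all exits are monochromatic triangles of a symmetric colour*.

Exits with $c(x,z)=i$ have mass $\nu_i\psi_i$. For a bounded Lipschitz function $\chi$, apply (5.10) to $1_S(x)\mathbf E_\tau\chi(|r_{x,\tau x}|)$. This gives $\sum\nu_i\chi(|r_i|)(\psi_i-1)=o(1)$, and therefore $|r_i|^2\to2$ in $L^1(\nu)$.

Consider the vector-valued function $b(x)=(|r_{x,\tau x}|-\sqrt2\,1_S(x))_\tau$, with the averaged norm in $\tau$. We have $\|b\|^2=o(\epsilon)$. Each of its two terms has $B$-value $o(\epsilon)$, so $\mathcal E(b)=o(\epsilon)$ as well.

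Applying (5.10) to $\min(F,1)1_{X\setminus S}$ shows that $F(z)=o(1)$ for almost all exits. Lemma 5.1 shows that $|\Sigma_x-\Sigma_y|^2$, which depends only on the colour, has $\nu$-mean $O(1)$.

By Markov's inequality, we can now choose a symmetric colour $j$ for which (a), (c) and (d) hold and
$$\mathbf E_j|\nabla(1_S-f_0)|^2+\mathbf E_j|\nabla b|^2=o(\epsilon\lambda).\tag{5.11}$$
Here the monochromatic exits supply both the common neighbours in (a) and the triangle in (d). Property (e) follows from Claim 5.3.

It remains to prove (b) for a colour $i=c(x,w)$ at bounded distance. In a random $j$-walk conditioned to have ends of colour $i$, each edge is uniformly distributed. So (5.11) holds with $i$ in place of $j$, and in particular $\psi_i\approx|r_i|^2/2$.

We have $h^2=\frac12(1-1/p)\mathbf E_\tau|r_{x,\tau x}|^2$. By the estimate for $b$, pairs with exactly one end in $S$ therefore contribute $\epsilon'\lambda(|r_i|^2+o(1))$ to $\mathbf E_i|\nabla g|^2$. By (5.3), pairs inside $S$ contribute $o(\epsilon\lambda)$.

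By coherence, the sums in (b) may be computed with $x\in S$, $y=\tau x$ and $w\sim P_i(x,\cdot)$, with weight $1/\lambda$. The event $w\notin S$ has mass $\psi_i$. On it, $y\in T(x,w)$ and $\sqrt2\langle\hat r_{xy},r_{xw}\rangle=|r_{xy}|/\sqrt2$, which tends to $1$ in mean square by the estimate for $b$.

On the event $w\in S$, we have $|\langle\hat r_{xy},r_{xw}\rangle|\le|g(x)-g(w)|$, whose square has integral $o(1)$. The part of this event where $y\in T(x,w)$ has mass $o(1)$, since the inner product is $\Omega(1)$ there. This proves (b). ∎
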